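# The Brjuno Function Estimates the Siegel Disks of Almost Every Map with a Hölder Error.

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f(z)=z+O(z^2)$ be holomorphic in the unit disk, let $r_f(\alpha)$ be the conformal radius of the Siegel disk of $e^{2\pi i\alpha}f$, and let $\Phi$ be Yoccoz's Brjuno function. Buff and Chéritat proved that $\Phi+\log r_f$ extends continuously to $\mathbb R$ when $f$ is a quadratic polynomial.

Under a mild growth condition, we characterize the maps $f$ for which this function is bounded, continuous, or Hölder. The only obstruction is the proximity of maps with a degenerate parabolic point. We deduce that $\Phi+\log r_f$ is Hölder on $\mathbb R$ for almost every polynomial of every degree, and almost surely for random power series. It is also Hölder when $r_f$ is replaced by its infimum over all univalent maps.

## 1. Introduction.

Let $p_n/q_n$ be the approximants of an irrational number $\alpha$. Set $\beta_{-1}=1$ and $\beta_n=|q_n\alpha-p_n|$. Fractions $p/q$ are in lowest terms, with $q>0$. We write $D(z,t)$ for a disk, $D_t=D(0,t)$ and $\mathbb D=D_1$.

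**Definition 1.** Yoccoz's Brjuno function is
$$\Phi(\alpha)=\sum_{n\ge0}\beta_{n-1}\log\frac{\beta_{n-1}}{\beta_n}.$$
The irrationals at which it is finite form the set $\mathcal B$ of Brjuno numbers.

Throughout, $f(z)=z+\sum_{k\ge2}a_kz^k$ is holomorphic in $\mathbb D$, and $f_\alpha=e^{2\pi i\alpha}f$. For irrational $\alpha$, a unique formal series $h(\zeta)=\zeta+\cdots$ satisfies $f_\alpha(h(\zeta))=h(e^{2\pi i\alpha}\zeta)$.

**Definition 2.** Let $r_f(\alpha)$ be the largest $r\ge0$ such that $h$ converges in $D_r$ and maps it into $\mathbb D$. For $\alpha\in\mathcal B$, set
$$\Upsilon_f(\alpha)=\Phi(\alpha)+\log r_f(\alpha).$$

The map $h$ is univalent on this disk, so $r_f(\alpha)$ is the conformal radius of the Siegel disk of $f_\alpha:\mathbb D\to\mathbb C$. When a polynomial is regarded as a map of the plane, as in Theorem 1(a), we replace $\mathbb D$ by $\mathbb C$ in the definition.

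For $f(z)=z+z^2$, the function $\Upsilon_f$ is bounded below by Yoccoz [Y] and above by Buff and Chéritat [BC1]. In [BC2] they proved Marmi's conjecture [Ma] that it extends continuously to $\mathbb R$. Marmi, Moussa and Yoccoz [MMY] conjectured that it is $1/2$-Hölder. Cheraghi and Chéritat [CC] proved this on the rotation numbers of high type, and treated the Inou–Shishikura class as well.

Behind these conjectures is the belief that $\Phi$ is the universal singular part of the size of a linearization domain. The proofs, however, depend on the presence of a single critical point. The upper bound extends to some special families, but it fails for $z+z^d$ when $d\ge3$ [BC3].

For general maps, the results we know of are qualitative. For each fixed $\alpha\notin\mathcal B$, most members of a suitable family are not linearizable [PM2]. Dudko, Luo and Zhang [DLZ] recently proved that the Brjuno condition is necessary for all polynomials, and Geyer [G] proved it for rational maps and meromorphic maps of finite type.

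We show that the theorem of Buff and Chéritat, with a Hölder modulus, holds for almost every map.

**Theorem 1.**

*(a) There is an absolute constant $\gamma>0$ such that, for every $d\ge2$ and Lebesgue almost every polynomial $f(z)=z+a_2z^2+\dots+a_dz^d$, the function $\Upsilon_f$ extends to a $\gamma$-Hölder function on $\mathbb R$. For $d\ge3$, the polynomials of degree $d$ for which it has no Hölder extension form a set of Hausdorff dimension $2d-4$, that is, of real codimension two.*

*(b) Let $L>0$ and let $(a_k)_{k\ge2}$ be independent complex random variables. Assume that $\mathbb E|a_k|\le k^L$ and that $a_k$ has a density bounded by $k^L$. Then almost surely $\Upsilon_f$ extends to a Hölder function on $\mathbb R$, with an exponent depending only on $L$. Almost surely, the set of irrational $\alpha$ for which $f_\alpha$ is linearizable is exactly $\mathcal B$.*

Part (b) assumes nothing about critical points or analytic continuation. Both parts follow from a necessary and sufficient condition on an individual map, Theorem 3 below.

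Let $\mathcal S$ be the class of univalent maps $f(z)=z+O(z^2)$ of $\mathbb D$, and let $r_{\mathcal S}(\alpha)=\inf_{f\in\mathcal S}r_f(\alpha)$. Yoccoz's theorem [Y] says that $\Phi+\log r_{\mathcal S}$ is bounded on $\mathcal B$.

**Theorem 2.** *The function $\Phi+\log r_{\mathcal S}$ extends to a Hölder function on $\mathbb R$.*

**Remark.** Problem OP2 of [Ab] asks whether this function is $1/2$-Hölder. Theorem 2 answers it except for the value of the exponent. Our exponents are small, and we do not prove the Marmi–Moussa–Yoccoz conjecture.

## 2. Statement of results.

### 2.1. Tame maps.

**Definition 3.** The map $f$ is *tame* if there are $K,c>0$ such that
$$c\,t^K\le\int_{D(z,t)}|f'|\le c^{-1}t^{-K}\qquad\text{whenever } D(z,2t)\subset\mathbb D.$$

Integrals over plane sets are taken with respect to area. By Koebe's theorem, all maps in $\mathcal S$ are tame with the same constants. Maps holomorphic near $\overline{\mathbb D}$ are tame, with $K=3$ if their critical points are simple. A tame map satisfies
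$$|f(z)|+|f'(z)|\le C(1-|z|)^{-K-2},\qquad |a_k|\le Ck^{K+2}.\tag{1}$$

### 2.2. Degenerate parabolic points.

At a rational rotation number we have
$$f_{p/q}^{\,q}(z)=z+A_{p/q}(f)\,z^{q+1}+O(z^{q+2}),$$
where the exponent on $f_{p/q}$ denotes iteration. The coefficient $A_{p/q}$ is a polynomial in $a_2,\dots,a_{q+1}$. It is homogeneous of weight $q$ when $a_k$ has weight $k-1$, and $\partial A_{p/q}/\partial a_{q+1}=q$. Replacing $f_{p/q}$ by $h^{-1}\circ f_{p/q}\circ h$ multiplies it by $h'(0)^q$. The parabolic point is *degenerate* if $A_{p/q}(f)=0$.

**Definition 4.** For $b(z)=\sum_{k=2}^{q+1}b_kz^k$, write $\|b\|=\max|b_k|$. Set
$$\delta_{p/q}(f)=\min\Big(1,\ \min\{\|b\|:A_{p/q}(f+b)=0\}\Big),\qquad \Gamma_{p/q}(f)=\max_k\Big|\frac{\partial A_{p/q}}{\partial a_k}(f)\Big|.$$

Thus $\delta_{p/q}(f)$ measures the distance from $f$ to the degenerate maps. Note that $\Gamma_{p/q}(f)\ge q$.

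**Definition 5.** For $\alpha\in\mathcal B$, set
$$e_n(\alpha)=\frac1{q_n}\min\Big(\log\frac1{\delta_{p_n/q_n}(f)},\ \log q_{n+1}\Big),\qquad E_f(\alpha)=\sum_{n\ge0}e_n(\alpha).$$

**Theorem 3.** *Let $f$ be tame.*

*(a) There is a constant $C$ such that $\frac12E_f-C\le\Upsilon_f\le E_f+C$ on $\mathcal B$. If these functions are bounded, then $r_f(\alpha)=0$ for every irrational $\alpha\notin\mathcal B$.*

*(b) The function $\Upsilon_f$ extends continuously to $\mathbb R$ if and only if no $\delta_{p/q}(f)$ vanishes and*
$$\lim_{N\to\infty}\ \sup_{\alpha\in\mathcal B}\ \sum_{n:\,q_n\ge N}e_n(\alpha)=0.$$

*(c) It extends to a Hölder function if and only if there are $c',\tau>0$ such that*
$$\delta_{p/q}(f)\ge c'q^{-\tau}\quad\text{for all }p/q.$$
*The exponent can then be chosen to depend only on $K$ and $\tau$.*

The next formula requires no nondegeneracy.

**Theorem 4.** *For every tame $f$ and every irrational $\alpha$,*
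$$r_f(\alpha)=\lim_{n\to\infty}\Gamma_{p_n/q_n}(f)^{-1/q_n}.$$

For quadratic polynomials, the corresponding formula with $|A|$ in place of $\Gamma$ is due to Chéritat [C1]. For cubic polynomials, the zeros of $A_{p_n/q_n}$ are related to the conformal radius in [C2] and [ACC].

### 2.3. The value at rational numbers.

If $p/q=p_n/q_n$, let $\Phi_{\rm trunc}(p/q)$ be the value at $\alpha=p/q$ of $\sum_{j<n}\beta_{j-1}\log(\beta_{j-1}/\beta_j)$. Both continued fraction expansions of $p/q$ give the same number [BC2, §2.2].

**Definition 6.** Set
$$\Upsilon_f(p/q)=\Phi_{\rm trunc}(p/q)+\frac1q\log\frac{2\pi}{q|A_{p/q}(f)|},\qquad \Upsilon^*_f(p/q)=\Phi_{\rm trunc}(p/q)+\frac1q\log\frac1{\Gamma_{p/q}(f)}.$$

The first formula is that of [BC2]. It gives the value of the continuous extension whenever there is one. The second quantity is always finite.

### 2.4. Strategy of the proof.

Suppose that $f_{p/q}$ is nearly conjugate to a rotation on a domain of conformal radius $\rho$. Cauchy's inequality bounds $\Gamma_{p/q}\rho^q$ by a power of $q$ (section 3). The main step is a converse: such a domain exists with $\Gamma_{p/q}\rho^q$ at least a negative power of $q$ (section 4).

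To prove it, we regard the differential of $A_{p/q}$ as a quadratic differential. Since $A_{p/q}$ is a conjugacy invariant, the associated area is almost invariant under the dynamics. Points at which its density is large therefore cannot escape quickly.

It follows that $|A_{p/q}|\rho^q$ equals $\delta_{p/q}$ up to powers of $q$. A normal form then gives the size of the Siegel disks near $p/q$ (section 5), and we sum along the continued fraction (section 6).

Comparing the mass of a quadratic differential with that of its image is Thurston's idea. It was applied to parabolic points in [E] and [BE], and to Siegel disks of finite type maps in [G]. The domains of bounded orbits and the averages of iterates used below also appear in [G]. The Cauchy estimate is of the kind used in [C1, C2], and the model vector field of section 5.4 is that of [BC2, §4].

**Conventions.** From now on $f$ is tame. Constants $C$ depend only on $(K,c)$ and exponents $\kappa$ only on $K$, unless stated otherwise. They may change from line to line. We write $X\preceq Y$ for $X\le Cq^\kappa Y$. When $f$ and $p/q$ are fixed, we write $A,\Gamma,\delta,r,\Upsilon$.

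## 3. Maps close to rotations.

### 3.1. Noble neighbors.

For $\alpha=[x_0;x_1,x_2,\dots]$, set
$$\alpha^{(n)}=[x_0;x_1,\dots,x_n,1,1,\dots],\qquad T_m(\alpha)=\sum_{j\ge m}\frac{\log 2q_{j+1}}{q_j}.$$
When $p/q=p_n/q_n$, we write $\theta=\alpha-p/q$ and $Q=q_{n+1}$. Then $1/(2qQ)\le|\theta|\le1/(qQ)$.

**Lemma 1.** *For $\alpha\in\mathcal B$,*
$$\Phi(\alpha)=\Phi_{\rm trunc}(p/q)+\frac1q\log\frac1{q^2|\theta|}+O(T_{n+1}(\alpha)).$$

**Proof.** Between $\alpha$ and $p/q$ we have $1\le\beta_{j-1}/\beta_j\le2q_{j+1}/q_j$ for $j<n$. So the $j$-th term of $\Phi$ has derivative $O(q_{j+1})$ there. The terms with $j<n$ therefore add up to $\Phi_{\rm trunc}(p/q)+O(1/Q)$.

Next, $\beta_n=q|\theta|$ and $q\beta_{n-1}=1-q_{n-1}\beta_n\ge1/2$. So the $n$-th term is $-q^{-1}\log(q^2|\theta|)+O(Q^{-1}\log2Q)$. The remaining terms add up to at most $T_{n+1}(\alpha)$. ∎

**Definition 7.** The number $\alpha$ is a *noble neighbor* of $p/q$ if $p/q=p_n/q_n$ and $\alpha=\alpha^{(n+1)}$.

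For any $Q_0\ge1$ there is a noble neighbor with $Q_0\le Q\le Q_0+2q$. For a noble neighbor,
$$T_{n+1}(\alpha)=O\Big(\frac{\log2Q}Q\Big),\qquad \Phi(\alpha)=\Phi_{\rm trunc}(p/q)+\frac{\log Q}q+O\Big(\frac{\log2q}q\Big),\tag{2}$$
with universal constants. For any irrational $\alpha$, both $\alpha^{(n)}$ and $\alpha^{(n+1)}$ are noble neighbors of $p_n/q_n$. The first has $Q\le2q_n$ and the second has $Q=q_{n+1}$.

We also have $\Phi(\alpha^{(n)})\to\Phi(\alpha)$. This follows from Lemma 1 if $\alpha\in\mathcal B$, and from Fatou's lemma otherwise.

### 3.2. Charts.

The constants in the rest of this section are universal. We use two classical facts.

**(K)** Let $h$ be univalent on $\mathbb D$, with $h(0)=0$ and $|h'(0)|=\rho$, and let $|w|\le1-\eta$. Then $|h(w)|\le\rho\eta^{-2}$. Moreover $h^{-1}$ is defined on $D(h(w),\rho\eta^2/C)$, and its derivative there is at most $C/(\rho\eta)$. These are consequences of Koebe's theorems.

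**(S)** If $\varphi:(\mathbb D,0)\to(\mathbb D,0)$ is holomorphic and $\varphi'(0)\in[1-\omega,1]$, then $|\varphi(\zeta)-\zeta|\le2\omega/(1-|\zeta|)$. Indeed, $1-\varphi(\zeta)/\zeta$ has nonnegative real part.

**Definition 8.** Let $G:\mathbb D\to\mathbb C$ be holomorphic and fix $0$ with multiplier $\Lambda\ne0$. A *chart of precision $\varepsilon$* for $G$ is a univalent map $h:(D_t,0)\to(\mathbb D,0)$, with $t\ge1$, such that $G\circ h=h\circ g$ on $\mathbb D$, where
$$g:\mathbb D\to D_t,\qquad g(\zeta)=\Lambda\zeta\,(1+u(\zeta)),\qquad|u|\le\varepsilon.$$
Its *size* is $|h'(0)|$.

For $s\le1$, the map $\zeta\mapsto h(s\zeta)$ is a chart of precision $\sup_{D_s}|u|$. If $r(\alpha)>0$, then $f_\alpha$ has a chart of precision $0$ and size $r(\alpha)$.

Suppose that $\varepsilon\le1/(Cq^2)$ and $\big||\Lambda|-1\big|\le\varepsilon$. Then the first $q$ iterates of $g$ are defined on $D_{1-1/(8q)}$, and there
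$$\Big|\frac{g^j(\zeta)}{\Lambda^j\zeta}-1\Big|\le2q\varepsilon\qquad(j\le q).\tag{3}$$

**Lemma 2.** *Let $h$ be a chart of precision $\varepsilon$ for $G$, with $|\Lambda|=1$. Let $\widetilde G=e^{2\pi i\theta}(G+b)$, where $\theta\in\mathbb C$, $b'(0)=0$ and $|b(z)|\le\beta|z|$ on $\mathbb D$. If $\eta\le1/2$ and $\varepsilon+|\theta|+\beta\le\eta^4/C$, then $\zeta\mapsto h((1-\eta)\zeta)$ is a chart for $\widetilde G$ of precision $\varepsilon+C(|\theta|+\beta)\eta^{-3}$.*

**Proof.** If $|\zeta|<1-\eta$, then $|g(\zeta)|<1-\eta/2$. By (K),
$$|\widetilde G(h(\zeta))-h(g(\zeta))|\le C(|\theta|+\beta)\,|h'(0)|\,\eta^{-2}.$$
By (K) again, $h^{-1}\circ\widetilde G\circ h$ is defined on $D_{1-\eta}$ and differs from $g$ by at most $C(|\theta|+\beta)\eta^{-3}$. Schwarz's lemma turns this into a bound on the relative error. ∎

The next lemma is a form of Brjuno's theorem. It is proved in the appendix.

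**Lemma 3.** *Let $\alpha\in\mathcal B$ and let $h$ be a chart for $f_\alpha$ of precision $\varepsilon$ and size $\rho$. Assume that $\varepsilon q_m\le1/16$ for some $m$, and set*
$$s=\exp\big(-2T_m(\alpha)-4\sqrt{\varepsilon q_m}\big).$$
*Then the normalized linearizing series of $g$ converges on $D_s$ and maps it into $\mathbb D$. In particular, $r(\alpha)\ge s\rho$.*

**Corollary 1.** *Let $\alpha$ be irrational and let $\alpha'\in\mathcal B$. Assume that they share an approximant $p/q$, of index $m$ for $\alpha'$, with $q\ge C$. Then*
$$\log r(\alpha')\ge\log r(\alpha)-2T_m(\alpha')-Cq^{-1/5}.$$
*Moreover, $r(\alpha^{(n)})\to r(\alpha)$ for every irrational $\alpha$.*

**Proof.** We may assume $r(\alpha)>0$ for the inequality. Since $|\alpha-\alpha'|\le2/q^2$, Lemma 2 with $\eta=q^{-1/5}$ gives a chart for $f_{\alpha'}$ of size $(1-\eta)r(\alpha)$ and precision $Cq^{-7/5}$. Apply Lemma 3.

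It follows that $\liminf r(\alpha^{(n)})\ge r(\alpha)$. The inequality $\limsup r(\alpha^{(n)})\le r(\alpha)$ follows from Montel's theorem applied to the linearizing maps. ∎

### 3.3. Upper bounds.

**Lemma 4.** *There is $c_0>0$ with the following property. If $\alpha=p/q+\theta$ is irrational and $|\theta|,\|b\|\le c_0q^{-7}$, then*
$$|A_{p/q}(f+b)|\,r(\alpha)^q\preceq|\theta|+\|b\|.$$
*In particular, $|A|\,r(\alpha)^q\preceq|\theta|$ and $\Gamma\,r(\alpha)^q\preceq1$.*

**Proof.** Assume $r(\alpha)>0$. Lemma 2, with $\eta=1/(2q)$ and $\beta=q\|b\|$, gives a chart $h$ for $(f+b)_{p/q}$. Its size is $(1-\eta)r(\alpha)$ and its precision is $\varepsilon=Cq^3(|\theta|+q\|b\|)$.

The coefficient of $\zeta^q$ in $g^q(\zeta)/\zeta$ is $A_{p/q}(f+b)\,h'(0)^q$. By (3), it is $O(q\varepsilon)$. The bound on $\Gamma$ follows from Cauchy's inequality in the variables $b_k$. ∎

## 4. An almost invariant quadratic differential.

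**Proposition 1.** *For every $p/q$ and every $\varepsilon\in(0,1/2)$, the map $f_{p/q}$ has a chart of precision $\varepsilon$ whose size $\rho$ satisfies*
$$\Gamma\rho^q\ge C^{-1}(\varepsilon/q)^\kappa.$$

### 4.1. Definitions.

Set $\lambda=e^{2\pi ip/q}$ and $F=\lambda f$. Fix an integer $N\ge2q$. In this section only, $X\preceq Y$ means $X\le CN^\kappa Y$.

Let $U_j$ be the component containing $0$ of the open set $\{z: z,F(z),\dots,F^j(z)\in\mathbb D\}$. It is simply connected by the maximum principle. Let $h_j:\mathbb D\to U_j$ be its Riemann map, with $h_j(0)=0$ and $R_j=h_j'(0)\in(0,1]$.

Let $\sigma=1/(CN)$ with $C$ large. If $\|b\|\le1$, the map $G=\lambda(f+b)$ satisfies $G(z)=\lambda z(1+O(|z|))$ on $D_{1/2}$, uniformly in $b$. Hence
$$\Big|\frac{G^j(z)}{\lambda^jz}-1\Big|\le\frac{|z|}\sigma\qquad(|z|<\sigma,\ j\le N).\tag{4}$$
Thus $D_\sigma\subset U_N$ and $|A_{p/q}(f+b)|\le\sigma^{-q}$. In particular $|A|,\Gamma\le\sigma^{-q}$. Euler's identity $qA=\sum(k-1)a_k\,\partial A/\partial a_k$, together with (1), gives $|A|\preceq\Gamma$.

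Define
$$S(z)=\sum_{k=2}^{q+1}\frac{\partial A}{\partial a_k}\,z^{-k-1}=qz^{-q-2}+\cdots.$$
Then $|S(z)|\preceq\Gamma$ for $|z|\ge1-1/N$. The derivative of $A_{p/q}$ in the direction of a germ $v=O(z^2)$ is $\operatorname{Res}_0(vS)$. Conjugating $F$ by $\mathrm{id}+tV$, with $V=O(z^2)$, does not change $A$. Differentiating in $t$ gives
$$\operatorname{Res}_0\big((V\circ F-F'V)\,S\big)=0\quad\text{for every holomorphic germ }V=O(z^2).\tag{5}$$

### 4.2. A small disk.

Set $s=\sigma^{2q+2}$.

**Lemma 5.** *There is an open set $B$, with $D_{s/2}\subset B\subset D_{2s}$, such that*
$$\int_{B\setminus F^{-1}(B)}|z|^{-q-2}\le C(|A|+\sigma^q).$$

**Proof.** Let $\psi=\frac1q\sum_{j<q}\lambda^{-j}F^j$. Then $\psi\circ F=\lambda\psi+\frac\lambda q(F^q-\mathrm{id})$. By (4), both $\psi(z)/z$ and $\psi'(z)$ are within $1/(10q)$ of $1$ on $D_{4s}$. So $\psi$ is univalent there. Let $B=\{z\in D_{4s}:|\psi(z)|<s\}$.

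For $z\in B$, Schwarz's lemma and (4) give
$$|F^q(z)/z-1-Az^q|\le2(|z|/\sigma)^{q+1}\le\sigma^q|z|^q.$$
Therefore $|\psi(F(z))|\le|\psi(z)|+ts$, where $t=C(|A|+\sigma^q)s^q\le1/(2q)$. So $B\setminus F^{-1}(B)$ lies in $\{(1-t)s\le|\psi|<s\}$. This set has area at most $Cts^2$, and $|z|^{-q-2}\le Cs^{-q-2}$ on it. ∎

### 4.3. The escaping points have little mass.

Let $m$ be the measure with density $|F'S|$. Let $D'=D_{1-1/N}$, and set
$$X=X_0=D'\setminus B,\qquad X_{j+1}=X\cap F^{-1}(X_j).$$

**Lemma 6.** *We have $m(X\setminus X_N)\preceq\Gamma$.*

**Proof.** Since $s\Gamma\le1$, we have $|F'S|\le Cq|z|^{-q-2}$ on $B$. Lemma 5 gives
$$m(B\setminus F^{-1}(B))\preceq\Gamma.\tag{6}$$

Let $Y\subset X$ be measurable. Let $\mu$ equal $|F'S|/(F'S)$ on $Y$ and $0$ elsewhere, and set
$$V(z)=\frac{z^2}\pi\int_{\mathbb C}\frac{\mu(w)}{w^2(z-w)}.\tag{7}$$
This function is continuous, has locally square integrable derivatives, and solves $\bar\partial V=\mu$. Near $0$ it is holomorphic and $O(z^2)$. Splitting the integral at $|w|=|z|/2$ and $|w|=2|z|$ gives
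$$|V(z)|\le C|z|\log(2+|z|/s).\tag{8}$$

Let $W=V\circ F-F'V$ and $F^*\mu=(\mu\circ F)\,\overline{F'}/F'$. Away from $0$ we have $\bar\partial(WS)=(F^*\mu-\mu)F'S$. By (5), $WS$ has no residue at $0$. Stokes' formula gives
$$\int_{D'}(F^*\mu-\mu)F'S=\frac1{2i}\oint_{\partial D'}WS\,dz.$$
The right side has modulus $\preceq\Gamma$, by (1), (8) and $\log(1/s)\preceq1$. On the left, $\int\mu F'S=m(Y)$, and the other term has modulus at most $m(D'\cap F^{-1}(Y))$. Together with (6), this yields
$$m(Y)\le m(X\cap F^{-1}(Y))+CN^\kappa\Gamma.$$
Apply this to $Y=X_0,\dots,X_{N-1}$ and add. Since $m(X)$ is finite, the lemma follows. ∎

### 4.4. From mass to conformal radius.

The escaping set might be very thin. The next lemma uses the first time at which escape occurs, when Cauchy's inequality still forces a definite thickness.

Let $Z$ be the set of zeros of $S$ in $\mathbb C$. There are fewer than $q$ of them, counted with multiplicity. Set $\ell=\sigma N^{-6}$.

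**Lemma 7.** *If $z_0\in\partial U_N$ and $\operatorname{dist}(z_0,Z)\ge\ell$, then $|S(z_0)|\preceq\Gamma$.*

**Proof.** We have $|z_0|\ge\sigma\ge\ell$, so $|S'/S|\le6q/\ell$ on $D(z_0,\ell/2)$. Let $\ell_1=\ell/(12q)$, and let
$$\Delta_j=D\Big(z_0,\ \ell_1\Big(1-\frac j{2N}\Big)\Big)\qquad(0\le j\le N).$$
Then $|S|\ge|S(z_0)|/2$ on $\Delta_0$, and $\Delta_0$ does not meet $B$. If $\Delta_0\not\subset D'$ we are done, because $|S|\preceq\Gamma$ outside $D'$. So assume $\Delta_0\subset X$.

Let $D''=D_{1-1/(2N)}$. The inclusions $F^j(\Delta_j)\subset D''$ cannot hold for all $j\le N$, since $z_0\in\partial U_N$. Let $j\ge1$ be the first index for which the inclusion fails, and choose $z\in\Delta_j$ with $F^j(z)\notin D''$.

On $\Delta_{j-1}$, the map $F^j$ is holomorphic, and $|F^j|\preceq1$ by (1). By Cauchy's inequality, there is $t$ with $1\preceq t$ such that $D(z,2t)\subset\Delta_{j-1}$ and $F^j(D(z,t))$ does not meet $D'$. Hence $D(z,t)\subset X\setminus X_N$. Tameness and Lemma 6 give
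$$\tfrac12|S(z_0)|\,c\,t^K\le m(D(z,t))\preceq\Gamma.\qquad∎$$

**Proof of Proposition 1.** The function $\zeta^{q+2}S(h_N(\zeta))$ is bounded and holomorphic in $\mathbb D$. Its value at $0$ is $qR_N^{-q-2}$. If $\nu$ is the harmonic measure of $U_N$ at $0$, subharmonicity gives
$$\log\frac{qR_N^{-q-2}}\Gamma\le\int_{\partial U_N}\log\frac{|S|}\Gamma\,d\nu.$$
On all of $\partial U_N$, the integrand is at most $\log(q\sigma^{-q-2})\le CN^2$. By Beurling's projection theorem, the points within $\ell$ of $Z$ have harmonic measure at most $Cq\sqrt{\ell/\sigma}\le CN^{-2}$. Lemma 7 applies to the other points. We conclude that
$$1\preceq\Gamma R_N^q.\tag{9}$$

Since $1=R_0\ge\dots\ge R_N\ge\sigma$, there is $j<N$ with $R_{j+1}/R_j\ge1-\omega$, where $\omega=N^{-1}\log(1/\sigma)$. Both $U_{j+1}$ and $F(U_{j+1})$ lie in $U_j$. So (S) applies to the two maps
$$h_j^{-1}\circ h_{j+1}\qquad\text{and}\qquad\lambda^{-1}\,h_j^{-1}\circ F\circ h_{j+1}.$$
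They are within $8q\omega$ of the identity on $D_{1-1/(4q)}$.

If $32q^2\omega<1$, the image of that disk under the first map contains $D_{1-1/(2q)}$, by Rouché's theorem. On $D_{1-1/(2q)}$, the map $h_j^{-1}\circ F\circ h_j$ is then within $16q\omega$ of the rotation by $\lambda$. So $\zeta\mapsto h_j((1-\frac1{2q})\zeta)$ is a chart of precision $32q\omega$, and its size satisfies $\rho^q\ge R_N^q/2$.

Take $N=\lceil C(q/\varepsilon)^4\rceil$ and apply (9). ∎

## 5. Siegel disks near a rational number.

### 5.1. The distance to the degenerate maps.

**Lemma 8.** *We have $\delta\Gamma\le q|A|$ and $|A|\preceq\delta\Gamma$.*

**Proof.** If $A=0$, then $\delta=0$. Otherwise $\delta>0$, and the polynomial $t\mapsto A_{p/q}(f+tz^k)$ has degree at most $q$ and no zero in $D_\delta$. Its logarithmic derivative at $0$ has modulus at most $q/\delta$. This proves the first inequality.

Let $c_1\le c_0$ be a small constant. Choose a noble neighbor $\alpha$ with $|\theta|\le c_1q^{-7}$ and $Q\preceq1$. Apply Proposition 1 with $\varepsilon=c_1q^{-4}$, then Lemma 2 with $\eta=1/(2q)$, then Lemma 3 with $m=n$. Since $e^{qT_n(\alpha)}\preceq1$, we get $1\preceq\Gamma r(\alpha)^q$. By Lemma 4,
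$$|A_{p/q}(f+b)|\preceq\Gamma\qquad\text{whenever }\|b\|\le c_0q^{-7}.$$
If $\delta\ge c_0q^{-7}/2$, the second inequality follows by taking $b=0$. Otherwise, apply Schwarz's lemma on the complex line joining $f$ to a nearest zero of $A_{p/q}$. ∎

### 5.2. A normal form.

**Lemma 9.** *There are $\rho,\theta_0>0$, with $1\preceq\Gamma\rho^q\le1$ and $1\preceq\theta_0$, such that for $|\theta|<\theta_0$ the map $f_{p/q+\theta}$ has a chart $h_\theta$ with $h_\theta'(0)=\rho$, in which*
$$u(\zeta)=a\zeta^q+v(\theta,\zeta),\qquad a=\frac{A\rho^q}q,\qquad|v(\theta,\zeta)|\preceq(|\theta|+|\zeta|^q)^2.$$
*Moreover, $\delta\preceq|a|\preceq\delta$.*

**Proof.** Take the chart of Proposition 1 with $\varepsilon=q^{-4}/C$. Rotate it so that its derivative at $0$ is positive, and shrink it if necessary so that its size is at most $\Gamma^{-1/q}$. Lemma 2, with $\eta=1/(2q)$, gives a single chart $h$ of precision $2\varepsilon$ for all the maps $f_{p/q+\theta}$ with $\theta$ complex and $|\theta|<\theta_0=\varepsilon q^{-3}/C$. The map $g=\Lambda\zeta(1+u)$ depends holomorphically on $\theta$.

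We improve this chart by averaging. Let $\varphi=\frac1q\sum_{j<q}\Lambda^{-j}g^j$. By (3) and Cauchy's inequality, $\varphi$ is univalent on $D_{1-1/(4q)}$, and the image contains $D_{1-3/(8q)}$. We have
$$\varphi\circ g=\Lambda\varphi+\frac\Lambda q(\Lambda^{-q}g^q-\mathrm{id}).$$
So $\varphi\circ g\circ\varphi^{-1}=\Lambda\zeta(1+u^+)$, where
$$u^+(\varphi(\zeta))=\frac\zeta{q\,\varphi(\zeta)}\Big(\prod_{j<q}\big(1+u(g^j(\zeta))\big)-1\Big).\tag{10}$$
After rescaling by $1-1/(2q)$, the map $h\circ\varphi^{-1}$ is a chart of precision $O(\varepsilon)$. The $q$-th power of the size has been divided by at most $2$. We perform this operation twice.

Let $I$ be the ideal generated by $\theta$ and $\zeta^q$ in $\mathbb C\{\theta,\zeta\}$. When $\theta=0$, the product in (10) is $g^q(\zeta)/\zeta=1+O(\zeta^q)$. So $u\in I$ after the first operation.

During the second operation, therefore, $g^j\in\lambda^j\zeta(1+I)$ and $\varphi^{\pm1}\in\zeta(1+I)$. Substituting an element of $\zeta(1+I)$ for $\zeta$ changes an element of $I$ by an element of $I^2$. Hence (10) gives
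$$u^+\equiv\frac1q\sum_{j<q}u(\lambda^j\zeta)\pmod{I^2}.$$
The right side is a series in $\theta$ and $\zeta^q$ that vanishes at $\zeta=0$. So the final chart has $u=a\zeta^q+v$, with $a$ constant and $v\in I^2$. Iterating $q$ times at $\theta=0$ shows that $qa=A\rho^q$.

We have $|v|\le2$ on $D_{\theta_0}\times\mathbb D$. Each function $t\mapsto v(t^q\theta,t\zeta)$ vanishes to order at least $2q$ at $0$. By Schwarz's lemma, $|v|\le2\max(|\theta|/\theta_0,|\zeta|^q)^2$. The last assertion follows from Lemma 8. ∎

### 5.3. A rough estimate.

**Proposition 2.** *There is $\theta_1$, with $1\preceq\theta_1$, such that every noble neighbor $\alpha$ of $p/q$ with $|\theta|\le\theta_1$ satisfies*
$$\min(1/\delta,\ Q^{1/2})\ \preceq\ Q\,\Gamma\,r(\alpha)^q\ \preceq\ \min(1/\delta,\ Q).$$

**Proof.** The upper bound follows from Lemma 4 and $\delta\Gamma\le q|A|$.

For the lower bound, restrict the chart $h_\theta$ to $D_s$. Its precision becomes $\varepsilon\preceq\delta s^q+s^{2q}+\theta^2$. Choose
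$$s^q=\frac1{Cq^\kappa}\min\Big(\frac1{\delta Q},\ \frac1{Q^{1/2}}\Big),\qquad\theta_1=\frac1{Cq^\kappa},$$
with $C$ and $\kappa$ large. Since $\theta^2Q\le|\theta|$, we get $\varepsilon Q\le1/(16q^2)$. Lemma 3 with $m=n+1$, together with (2), gives $(s\rho)^q\preceq r(\alpha)^q$. ∎

**Corollary 2.** *Let $\alpha$ be any noble neighbor of $p/q$, and let $e=q^{-1}\min(\log(1/\delta),\log Q)$. Then*
$$\tfrac12e-Cq^{-1/5}\le\Upsilon(\alpha)-\Upsilon^*(p/q)\le e+Cq^{-1/5}.$$

**Proof.** By (2),
$$q\big(\Upsilon(\alpha)-\Upsilon^*(p/q)\big)=\log\big(Q\,\Gamma\,r(\alpha)^q\big)+O(\log2q).\tag{11}$$
So Proposition 2 settles the case $|\theta|\le\theta_1$.

Otherwise $Q\preceq1$, and $e=O(q^{-1}\log2q)$. Choose a second noble neighbor $\alpha'$ with $|\theta'|\le\theta_1$ and $Q'\preceq1$. By (11), it suffices to show that $|\log r(\alpha)-\log r(\alpha')|\le Cq^{-1/5}$.

For large $q$, apply Corollary 1 in both directions. For bounded $q$, both radii lie in $[1/C,1]$. This follows from Lemma 3 with $m=0$, applied to the chart $\zeta\mapsto\zeta/C$. ∎

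### 5.4. A sharp estimate.

**Proposition 3.** *There are $C$ and $\kappa$ such that every noble neighbor $\alpha$ of $p/q$ with $|\theta|\le(\delta/q)^\kappa/C$ satisfies*
$$|\Upsilon(\alpha)-\Upsilon(p/q)|\le CQ^{-1/30}.$$

**Proof.** Write $t=|\theta|$, $\eta=t^{1/10}$ and $\Lambda=e^{2\pi i\alpha}$. Choose $C$ and $\kappa$ so that $t$ is small and $t^{-1/100}$ exceeds $q$, $1/\theta_0$, $2\pi/|a|$ and the factor implicit in the bound on $v$ in Lemma 9. Set
$$R=\Big(\frac{2\pi qt}{|A|}\Big)^{1/q}.$$
By Lemma 1 and (2), it suffices to prove that $r(\alpha)=R\,(1+O(t^{1/30}))$.

*Step 1: a better chart.* Choose $\chi\in\mathbb C$ with $\chi^q=2\pi i\theta/a$, so that $\rho|\chi|=R$. The map
$$k(\xi)=\chi\,\xi\,(1-\xi^q)^{-1/q}$$
is univalent on $\mathbb D$. It linearizes the vector field $\zeta(2\pi i\theta+a\zeta^q)\,\partial_\zeta$. On $D_{1-\eta}$ we have $|k|^q\le|\chi|^q/\eta\le t^{0.89}$, and
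$$\frac{k(\Lambda\xi)}{\Lambda k(\xi)}=\Big(\frac{1-\xi^q}{1-e^{2\pi iq\theta}\xi^q}\Big)^{1/q}=1+a\,k(\xi)^q+O(qt^2\eta^{-2}).$$
Let $g$ be the map $f_\alpha$ read in the chart $h_\theta$. Lemma 9 gives $g(k(\xi))=k(\Lambda\xi)\,(1+O(t^{1.7}))$ on $D_{1-\eta}$. By (K), $k^{-1}\circ g\circ k$ is within $O(t^{1.4})$ of the rotation by $\Lambda$ there.

Set $H=h_\theta\circ k$ on $D_{1-\eta}$. Then $\xi\mapsto H((1-2\eta)\xi)$ is a chart for $f_\alpha$ of precision $O(t^{1.4})$ and size $(1-2\eta)R$.

*Step 2: the lower bound.* We have $t^{-0.9}\le Q\le1/t$. Apply Lemma 3 with $m=n+1$. It gives a holomorphic map $\varphi:D_{1-C\eta}\to D_{1-\eta}$, with $\varphi(0)=0$ and $\varphi'(0)=1$, such that $L=H\circ\varphi$ linearizes $f_\alpha$. Hence $r(\alpha)\ge R(1-C\eta)$.

*Step 3: the upper bound.* The map $L$ extends univalently to $D_{r(\alpha)/R}$. We show that it has definite distortion near $\xi=1$.

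Let $s=t^{1/30}=\eta^{1/3}$, $\xi_1=1-s$ and $\xi_2=1-2s$. By (S) and Cauchy's inequality,
$$\varphi(\xi_i)=\xi_i+O(s^2),\qquad\varphi'(\xi_i)=1+O(s).$$
Since $k'(\xi)=\chi(1-\xi^q)^{-1-1/q}$ and $qs$ is small,
$$\frac{|k'(\varphi(\xi_1))|}{|k'(\varphi(\xi_2))|}\ge\frac74.$$

The segment from $\varphi(\xi_1)$ to $\varphi(\xi_2)$ has length $O(s)$. On it, $|k'/k|\le C/(qs)$ and $\log(1/|k|)\ge\frac1{2q}\log(1/t)$. The hyperbolic metric of $\mathbb D$ is at most $|d\zeta|/(|\zeta|\log(1/|\zeta|))$. So the image of the segment under $k$ has hyperbolic length $O(1/\log(1/t))$. By Koebe's theorem, the ratio of the values of $h_\theta'$ at its two ends is close to $1$.

It follows that $|L'(\xi_1)/L'(\xi_2)|\ge3/2$. Since $\xi_1-\xi_2=s$, Koebe's theorem applied to $L$ forces $r(\alpha)/R\le1+Cs$. ∎

**Corollary 3.** *Assume that $\delta\ge c'q^{-\tau}$ for a given $p/q$. Then every noble neighbor $\alpha$ of $p/q$ satisfies*
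$$|\Upsilon(\alpha)-\Upsilon(p/q)|\le C'Q^{-\gamma}.$$
*Here $\gamma>0$ depends only on $K$ and $\tau$, and $C'$ only on $K,c,c',\tau$.*

**Proof.** If Proposition 3 does not apply, then $Q\le1/|\theta|\le C'q^{\kappa(1+\tau)}$. By Lemma 8, $|\Upsilon(p/q)-\Upsilon^*(p/q)|\le C'q^{-1}\log2q$. Corollary 2 then bounds $|\Upsilon(\alpha)-\Upsilon(p/q)|$ by $C'q^{-1/5}$, which is at most a constant times a negative power of $Q$. ∎

## 6. Proof of Theorems 3 and 4.

### 6.1. The formula for the radius.

Apply Corollary 2 and (11) to the noble neighbor $\alpha^{(n)}$ of $p_n/q_n$, for which $Q\le2q_n$. We get
$$\log r(\alpha^{(n)})=-\frac1{q_n}\log\Gamma_{p_n/q_n}+O(q_n^{-1/5}).$$
Since $r(\alpha^{(n)})\to r(\alpha)$, this proves Theorem 4. ∎

### 6.2. Boundedness.

Let $\alpha\in\mathcal B$. Apply Corollary 2 to the noble neighbors $\alpha^{(j+1)}$ and $\alpha^{(j)}$ of $p_j/q_j$, subtract, and sum over $j\ge n$. The denominators grow exponentially and $\Upsilon(\alpha^{(j)})\to\Upsilon(\alpha)$. Therefore
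$$\frac12\sum_{j\ge n}e_j(\alpha)-Cq_n^{-1/5}\le\Upsilon(\alpha)-\Upsilon(\alpha^{(n)})\le\sum_{j\ge n}e_j(\alpha)+Cq_n^{-1/5}.\tag{12}$$
The number $\Upsilon(\alpha^{(0)})$ does not depend on $\alpha$. So the case $n=0$ gives the inequalities of Theorem 3(a).

If $\Upsilon$ is bounded and $\alpha\notin\mathcal B$ is irrational, then $\Phi(\alpha^{(n)})\to\infty$. Hence $r(\alpha)=\lim r(\alpha^{(n)})=0$. ∎

### 6.3. Continuity.

Assume that $\Upsilon$ extends continuously. Being periodic, it is bounded and uniformly continuous. By part (a), no $\delta_{p/q}$ vanishes. Since $|\alpha-\alpha^{(n)}|\le2/q_n^2$, the left inequality in (12) shows that the tails of $E_f$ tend to $0$ uniformly.

Conversely, assume the two conditions of Theorem 3(b). It suffices to show that $\Upsilon|_{\mathcal B}$ has a finite limit at every real number $x$.

If $x$ is irrational, then $\alpha^{(n)}=x^{(n)}$ for $\alpha$ near $x$. By (12), the oscillation of $\Upsilon$ at $x$ is zero.

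If $x=p/q$ and $\alpha\to x$, then $p/q$ is eventually an approximant $p_n/q_n$ of $\alpha$, and $q_{n+1}\to\infty$. By (12), $\Upsilon(\alpha)-\Upsilon(\alpha^{(n+1)})\to0$. By Proposition 3, $\Upsilon(\alpha^{(n+1)})\to\Upsilon(p/q)$. ∎

### 6.4. Hölder continuity.

**Lemma 10.** *Let $Y:\mathcal B\cup\mathbb Q\to\mathbb R$ have period $1$. Assume that $Y(\alpha^{(n)})\to Y(\alpha)$ for every $\alpha\in\mathcal B$. Assume also that $|Y(\alpha)-Y(p/q)|=O(Q^{-\gamma})$, uniformly over all rationals and their noble neighbors. Then $Y$ extends to a $\gamma/2$-Hölder function on $\mathbb R$.*

**Proof.** We have $Y(\alpha^{(j+1)})-Y(\alpha^{(j)})=O(q_j^{-\gamma})$. Summing over $j\ge n+1$ gives, for every $\alpha\in\mathcal B$,
$$|Y(\alpha)-Y(p_n/q_n)|=O(q_{n+1}^{-\gamma})=O(|\alpha-p_n/q_n|^{\gamma/2}).\tag{13}$$
In particular, $Y$ is bounded.

Let $\alpha,\alpha'\in\mathcal B$ be distinct. Suppose that their expansions first differ at the index $n+1\ge0$, with $x_{n+1}<x'_{n+1}$.

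If $x'_{n+1}=x_{n+1}+1$ and $x_{n+2}=1$, then $[x_0;\dots,x_{n+1},1]$ is a common approximant lying between $\alpha$ and $\alpha'$. Apply (13) to it.

Otherwise, $\alpha$ and $\alpha'$ are separated by the interval of numbers whose expansion begins with $x_0,\dots,x_{n+1}+1$, or by the one for $x_0,\dots,x_{n+1},1$. So $|\alpha-\alpha'|\ge1/(8q_{n+1}^2)$. If $n=-1$, use the boundedness of $Y$. If $n\ge0$, apply (13) to the common approximant $p_n/q_n$, noting that $q'_{n+1}\ge q_{n+1}$.

In all cases $|Y(\alpha)-Y(\alpha')|=O(|\alpha-\alpha'|^{\gamma/2})$. By (13), the extension agrees with $Y$ on $\mathbb Q$. ∎

Corollary 3 and Lemma 10 show that the condition of Theorem 3(c) is sufficient.

Conversely, assume that $\Upsilon$ is $\gamma$-Hölder. Then no $\delta_{p/q}$ vanishes. Suppose that $\delta=\delta_{p/q}<(2q)^{-\tau}$ for some $p/q$, where $\tau$ is large. Choose noble neighbors $\alpha,\alpha'$ with $Q\ge1/\delta$ and $\delta^{-1/4}\le Q'\le2\delta^{-1/4}$. Proposition 2 applies to both, and (11) gives
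$$q\big(\Upsilon(\alpha)-\Upsilon(\alpha')\big)\ge\tfrac14\log(1/\delta)-C\log2q\ge(\tau/4-C)\log2q.$$
Since $|\alpha-\alpha'|\le2\delta^{1/4}$, the left side is $O(q\delta^{\gamma/4})$, which is bounded once $\tau\ge4/\gamma$. This is impossible when $\tau$ is large enough. Theorem 3 is proved. ∎

## 7. Proof of Theorem 1.

### 7.1. Random series.

We first check tameness. Almost surely $|a_k|\le k^{L+2}$ for all large $k$, which gives the upper bound in Definition 3.

Let $z\ne0$ be a point of $\mathbb D\cap2^{-j}\mathbb Z[i]$. Condition on all coefficients except $a_2$. The probability that $|f'(z)|<2^{-3j}$ is then $O(2^{-4j})$. There are $O(2^{2j})$ such points. By the Borel–Cantelli lemma, almost surely $|f'(z)|\ge c\,2^{-3j}$ at all these points, for some $c>0$. Since $|f'|$ is subharmonic, the lower bound in Definition 3 holds with exponent $5$.

Almost surely no $A_{p/q}(f)$ vanishes, since $A_{p/q}$ is affine and nonconstant in $a_{q+1}$.

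Fix $p/q$ and $k\le q+1$, and condition on all coefficients except $a_k$. If $|\partial A/\partial a_k|>q^{L+4}|A|$, then $a_k$ lies within $q^{-L-3}$ of one of at most $q$ roots. This has probability $O(q^{-L-5})$. These probabilities are summable over $k$, over $p$ modulo $q$, and over $q$.

So almost surely $\Gamma\le q^{L+4}|A|$ for all large $q$. By Lemma 8, the condition of Theorem 3(c) holds. Parts (c) and (a) of Theorem 3 now give Theorem 1(b). ∎

### 7.2. Polynomials.

Let $f$ be a polynomial of degree $d\ge2$. In this subsection, the constants $C$ may depend on $f$. Set
$$\Gamma^{(d)}=\max_{2\le k\le d}\Big|\frac{\partial A}{\partial a_k}\Big|.$$
Replacing $f(z)$ by $f(Rz)/R$ adds a constant to $\Upsilon_f$ and changes $\Gamma^{(d)}/|A|$ by a bounded factor. We may thus assume that $|f(z)|\ge2|z|$ for $|z|\ge1/4$. The critical points and all the Siegel disks then lie in $D_{1/4}$. So the two versions of Definition 2 agree.

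**Lemma 11.** *For all large $q$, we have $\Gamma\preceq\Gamma^{(d)}$, with an absolute exponent $\kappa$.*

**Proof.** We use the notation of section 4, with $N=2q$. Let $P$ be the sum of the terms of degree at most $-3$ in the Laurent expansion of $F'S$. For every germ $v=O(z^2)$,
$$\operatorname{Res}_0(vS)=\operatorname{Res}_0(vP/F').\tag{14}$$

Let $w$ be a zero of $F'$ of order $\nu$, and let $1\le j\le\nu$. The polynomial $v=z^2F'(z)/(z-w)^j$ has degree at most $d$, so the left side of (14) is $O(\Gamma^{(d)})$. The right side equals $-\operatorname{Res}_w(z^2P/(z-w)^j)$, because there is no residue at infinity. Since $w\ne0$, we obtain
$$P(w),\,P'(w),\dots,P^{(\nu-1)}(w)=O(\Gamma^{(d)}).\tag{15}$$

Let $\mu=|P|/P$ on $X=\mathbb D\setminus B$ and $\mu=0$ elsewhere. Define $V$ by (7). We apply Stokes' formula in $\mathbb C$ to $(V\circ F/F'-V)P$.

There is no contribution from $0$, by (5) and (14). There is none from infinity, by (8). The function $V$ is locally Hölder of every exponent less than $1$, so $(V\circ F-V(F(w)))/F'$ is bounded near each critical point $w$. Hence
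$$\int_{\mathbb C}(F^*\mu-\mu)P=-\pi\sum_{F'(w)=0}V(F(w))\operatorname{Res}_w\frac P{F'}.$$
By (8) and (15), the right side has modulus $\preceq\Gamma^{(d)}$.

Now $F^{-1}(X)\subset D_{1/2}$, and $|P|\le Cq|z|^{-q-2}$ on $B$. Euler's identity gives $|A|\le C\Gamma^{(d)}$. Using Lemma 5 as in the proof of Lemma 6, we get
$$\int_{1/2<|z|<1}|P|\preceq\Gamma^{(d)}+\sigma^q.$$
The same bound holds for $|P|$ on $|z|=3/4$, by the mean value inequality. It then holds for $|z|\ge3/4$, by the maximum principle.

Finally, (14) gives
$$\frac{\partial A}{\partial a_k}=\frac1{2\pi i}\oint_{|z|=1}\frac{z^kP}{F'}\,dz-\sum_{F'(w)=0}\operatorname{Res}_w\frac{z^kP}{F'}.$$
With (15), this yields $\Gamma\preceq\Gamma^{(d)}+\sigma^q$. Since $\Gamma\ge1$, the term $\sigma^q$ can be absorbed for large $q$. ∎

We return to the unnormalized coefficients. Let $Z_{p/q}\subset\mathbb C^{d-1}$ be the zero set of $A_{p/q}$ on the polynomials $z+a_2z^2+\dots+a_dz^d$. It is a hypersurface of degree at most $q$, because quadratic parabolic points are nondegenerate (see [BC2, §3.1]).

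Suppose that $f$ lies on no $Z_{p/q}$, and that $\operatorname{dist}(f,Z_{p/q})\ge q^{-\tau}$ for all large $q$. As in Lemma 8, $\Gamma^{(d)}\le q^{1+\tau}|A|$ for these $q$. By Lemmas 11 and 8, the rescaled map satisfies the condition of Theorem 3(c). If the critical points are simple, then $K=3$, and the Hölder exponent depends only on $\tau$.

It remains to measure the set where this fails. Inside a fixed ball, $Z_{p/q}$ has $(2d-4)$-dimensional volume $O(q)$. By Lelong's lower bound for the volume of an analytic set, its $\varepsilon$-neighborhood is covered there by $O(q\varepsilon^{4-2d})$ balls of radius $3\varepsilon$.

Take $\varepsilon=q^{-\tau}$, and sum over $p$ modulo $q$ and over $q$. The points lying in infinitely many of these neighborhoods form a set of Hausdorff dimension at most $2d-4+3/\tau$.

The choice $\tau=2$ proves the first assertion of Theorem 1(a). Letting $\tau\to\infty$ bounds the dimension of the exceptional set by $2d-4$. For $d\ge3$, this set contains all polynomials of degree $d$ with $a_2=A_{0/1}(f)=0$. So its dimension is exactly $2d-4$. ∎

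## 8. Proof of Theorem 2.

The maps of $\mathcal S$ are uniformly tame, so all constants here are universal. Fix $p/q$, and let $A_{\mathcal S}=\max_{f\in\mathcal S}|A_{p/q}(f)|$.

**Lemma 12.** *Every $f\in\mathcal S$ satisfies $\Gamma_{p/q}(f)\preceq A_{\mathcal S}$.*

**Proof.** Let $t=1-1/(2q)$ and $\tilde f(z)=f(tz)/t$. By homogeneity, $\Gamma_{p/q}(\tilde f)\ge\Gamma_{p/q}(f)/2$. By (K), $|\tilde f(z)-\tilde f(w)|\ge|z-w|/(Cq^2)$ on $\mathbb D$. So $\tilde f+bz^k\in\mathcal S$ whenever $2\le k\le q+1$ and $|b|\le1/(Cq^3)$. Apply Cauchy's inequality in $b$. ∎

Set $Y=\Phi+\log r_{\mathcal S}$ on $\mathcal B$, and
$$Y(p/q)=\Phi_{\rm trunc}(p/q)+\frac1q\log\frac{2\pi}{qA_{\mathcal S}}=\min_{f\in\mathcal S}\Upsilon_f(p/q).$$
We check the hypotheses of Lemma 10.

Let $\alpha\in\mathcal B$. Corollary 1, applied in both directions, shows that $\log r_f(\alpha^{(n)})\to\log r_f(\alpha)$ uniformly in $f$. Hence $Y(\alpha^{(n)})\to Y(\alpha)$.

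Now let $\alpha$ be a noble neighbor of $p/q$.

*The upper bound.* Let $f\in\mathcal S$ realize $A_{\mathcal S}$. Lemmas 8 and 12 give $1\preceq\delta_{p/q}(f)$. By Corollary 3,
$$Y(\alpha)\le\Upsilon_f(\alpha)\le Y(p/q)+CQ^{-\gamma}.$$

*The lower bound.* Let $f\in\mathcal S$ be arbitrary, and let $\delta=\delta_{p/q}(f)$. By Proposition 2 and Lemma 12, there is $M=Cq^\kappa$ such that
$$M\,Q\,A_{\mathcal S}\,r_f(\alpha)^q\ge\min(1/\delta,\ Q^{1/2})\qquad\text{if }|\theta|\le\theta_1.\tag{16}$$
Set $\delta_0=1/(2\pi M)$. Choose $Q_0\preceq1$ so large that $Q\ge Q_0$ implies $|\theta|\le\theta_1$, $Q^{1/2}\ge1/\delta_0$, and the hypothesis of Proposition 3 for every $\delta\ge\delta_0$. There are three cases.

1. If $Q<Q_0$, Corollary 2 and Lemma 12 give $\Upsilon_f(\alpha)\ge Y(p/q)-Cq^{-1/5}$. The error is $O(Q^{-\gamma})$ for a universal $\gamma>0$.

2. If $Q\ge Q_0$ and $\delta\ge\delta_0$, Proposition 3 gives $\Upsilon_f(\alpha)\ge Y(p/q)-CQ^{-1/30}$.

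3. If $Q\ge Q_0$ and $\delta<\delta_0$, then (16) gives $r_f(\alpha)^q\ge2\pi q|\theta|/A_{\mathcal S}$. By Lemma 1, $\Upsilon_f(\alpha)\ge Y(p/q)-CQ^{-1/2}$.

Taking the infimum over $f$, we obtain $|Y(\alpha)-Y(p/q)|\le CQ^{-\gamma}$ for a universal $\gamma>0$. Lemma 10 completes the proof. ∎

**Remark.** In [Ab], the infimum is taken over the radii of convergence of the linearizing series. This gives the same function $r_{\mathcal S}$. Indeed, suppose that $h$ converges beyond the radius $r=r_f(\alpha)$. Then $|h(\zeta_0)|=1$ for some $\zeta_0$ with $|\zeta_0|=r$, and $h'(\zeta_0)\ne0$ by Hopf's lemma. The conjugacy equation continues $f$ across $h(\zeta_0)$. So the two radii agree when the unit circle is a natural boundary for $f$. Such maps are dense in $\mathcal S$, and $r_f(\alpha)$ is upper semicontinuous in $f$.

## Appendix A. Proof of Lemma 3.

The argument is the majorant method of Siegel and Brjuno [Br].

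Write $g(\zeta)=\Lambda\zeta+\sum_{j\ge2}g_j\zeta^j$, so that $|g_j|\le\varepsilon$. The coefficients of the linearizing series satisfy $\varphi_1=1$ and
$$(\Lambda^k-\Lambda)\varphi_k=\sum_{j\ge2}g_j\sum_{k_1+\dots+k_j=k}\varphi_{k_1}\cdots\varphi_{k_j}.$$
Consider rooted plane trees in which every internal vertex has at least two children. The *weight* $w$ of an internal vertex is the number of leaves below it, minus one. Let $\|x\|$ denote the distance from a real number $x$ to $\mathbb Z$. Then
$$|\varphi_k|\le\sum_{\text{trees with }k\text{ leaves}}\ \ \prod_{\text{internal vertices}}\frac\varepsilon{4\|w\alpha\|}.$$

Call an internal vertex *$n$-resonant* if $\|w\alpha\|<1/(4q_n)$. Recall that $\|j\alpha\|>1/(2q_n)$ for $0<j<q_n$. So resonant weights are at least $q_n$, and distinct resonant weights differ by at least $q_n$.

We claim that a tree whose root has weight $w$, and which contains an $n$-resonant vertex, contains at most $2w/q_n-1$ of them. Apply induction to the subtrees at the highest resonant vertices strictly below the root. Their weights add up to less than $w$. This proves the claim if the root is not resonant, or if there are at least two such subtrees. If the root is resonant and there is exactly one, its weight is at most $w-q_n$. If there is none, then $w\ge q_n$. The claim follows in both cases.

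A vertex that is not $m$-resonant contributes a factor at most $\varepsilon q_m$. Any other vertex contributes at most $\varepsilon q_{n+1}$, where $n\ge m$ is the largest index for which it is resonant. Therefore $|\varphi_k|\le e^{2kT_m(\alpha)}y_k$, where $y(x)=\sum y_kx^k$ solves
$$y=x+\omega\,\frac{y^2}{1-y},\qquad\omega=\varepsilon q_m.$$

For $0\le x\le1-2\sqrt\omega$, the right side is increasing in $y$ and maps $[0,1-\sqrt\omega]$ into itself. Iterating from $y=0$ shows that the series $y(x)$ converges, with sum at most $1-\sqrt\omega$. Finally, $1-2\sqrt\omega\ge e^{-4\sqrt\omega}$ when $\omega\le1/16$. ∎
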